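\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{spheresagain}{Theorem \ref{spheres}}
\newtheorem*{largeagain}{Theorem \ref{large}}
\newtheorem*{pairsagain}{Theorem \ref{pairs}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}

\title{Nonpositive Curvature and the Shape of the BNS Invariant of Artin Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every Artin group, the complement of the Bieri--Neumann--Strebel invariant is a finite union of rationally defined great subspheres. For Artin groups of large type we compute the invariant completely, by reducing it to a generation problem in a free group. In particular, we determine which of these groups have finitely generated commutator subgroup. The main tool is a nonpositively curved variant of the Artin complex in which the generators are grouped into blocks chosen by a character.
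\end{abstract}

\maketitle

\section{Introduction}

One way to take a finitely generated group apart is to map it onto an abelian group and study the kernel. Bieri, Neumann, and Strebel \cite{BNS} showed that a single open subset of a sphere records which of these kernels are finitely generated. In this paper we use actions on nonpositively curved complexes to find the shape of this subset for all Artin groups, and to compute it for those of large type.

Let $\Gamma$ be a finite simplicial graph with vertex set $S$, in which each edge $e=\{s,t\}$ has an integer label $m_e\geq 2$. The \textbf{Artin group} $A_\Gamma$ is generated by $S$, with one relation $sts\cdots=tst\cdots$ for each edge, both sides having $m_e$ letters. It is of \textbf{large type} if no label equals $2$. We write $A_T$ for the subgroup generated by $T\subseteq S$.

A \textbf{character} of a finitely generated group $G$ is a nonzero homomorphism $\chi\colon G\to\R$. We call $\chi(g)$ the \textbf{height} of $g$. Characters up to positive scaling form a sphere $S(G)$. The \textbf{BNS invariant} $\Sigma^1(G)\subseteq S(G)$ consists of the classes $[\chi]$ for which the elements of nonnegative height span a connected subgraph of a Cayley graph. A \textbf{rational subsphere} of $S(G)$ is the set $S(G,N)$ of classes vanishing on some subgroup $N$.

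\begin{defn}
Let $\chi$ be a character of $A_\Gamma$. A vertex $s$ is \textbf{dead} if $\chi(s)=0$, and \textbf{living} otherwise. An edge $\{s,t\}$ between living vertices is \textbf{dead} if its label is even and at least $4$ and $\chi(st)=0$, and \textbf{living} otherwise. The living vertices and edges form the \textbf{living subgraph} $L(\chi)$. It is \textbf{dominant} if every dead vertex has a living neighbor in $\Gamma$.
\end{defn}

By work of Meier, Meinert, and VanWyk \cite{Me,MMV}, $[\chi]$ lies in $\Sigma^1(A_\Gamma)$ whenever $L(\chi)$ is connected and dominant. The converse was proposed by Almeida and Kochloukova \cite{AK,Al} and is called the $\Sigma^1$-conjecture. The classes for which it has been verified include:
\begin{itemize}
\item right-angled Artin groups \cite{MV};
\item Artin groups whose defining graph has circuit rank at most two \cite{MMV,AK,Al};
\item Artin groups in which a single prime divides $m_e/2$ for all even labels $m_e\geq4$ \cite{EM,EF};
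\item a family of even Artin groups \cite{Ko}, and more generally balanced Artin groups \cite{EF}.
\end{itemize}

For an arbitrary finitely generated group, the complement of $\Sigma^1$ need not be a rational polyhedron \cite{BNS}. Kochloukova showed that it is a finite union of rational subspheres for any Artin group that satisfies the $\Sigma^1$-conjecture \cite[Proposition B]{Ko}. Our first result removes this hypothesis.

\begin{thm}\label{spheres}
Let $A_\Gamma$ be any Artin group. Whether $[\chi]$ lies in $\Sigma^1(A_\Gamma)$ depends only on the subgraph $L(\chi)\subseteq\Gamma$. The complement of $\Sigma^1(A_\Gamma)$ is a finite union of rational subspheres.
\end{thm}

For example, it follows that finite generation of the commutator subgroup can be tested on the characters with values in $\{-1,0,1\}$ on $S$ (Corollary \ref{kernels}).

In large type we can say exactly which subspheres occur. Take a free group with a basis element $x_s$ for each living vertex $s$. Let $F_\chi$ be the subgroup generated by all the elements $x_sx_t^{-1}$, and let $H_\chi\leq F_\chi$ be generated by
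\[
x_sx_t^{-1}\ \text{ for living edges }\{s,t\},\qquad (x_sx_t^{-1})^{m_e/2}\ \text{ for dead edges }e=\{s,t\}.
\]

\begin{thm}\label{large}
Let $A_\Gamma$ be of large type. Then $[\chi]\in\Sigma^1(A_\Gamma)$ if and only if $L(\chi)$ is dominant and $H_\chi=F_\chi$. In an arbitrary Artin group these two conditions are sufficient. They are also necessary provided that no edge labeled $2$ joins two vertices which both lie on dead edges.
\end{thm}

The equality $H_\chi=F_\chi$ can be checked by Stallings folding \cite{St}. In large type, one can therefore list the subspheres and decide whether any given subgroup containing the commutator subgroup is finitely generated. Escart\'in-Ferrer \cite{EF} records finite generation of the commutator subgroup as an open question for 2-dimensional Artin groups, and Theorem \ref{large} answers it for those of large type. The condition $H_\chi=F_\chi$ is strictly weaker than connectedness of $L(\chi)$ (Example \ref{example}), so neither theorem could have been obtained by way of the $\Sigma^1$-conjecture.

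Both results rest on a local-to-global principle. For disjoint nonempty $T,U\subseteq S$, let $B(T,U)$ be the graph whose vertices are the left cosets of $A_T$ and $A_U$ in $A_{T\cup U}$, and in which each $g\in A_{T\cup U}$ is an edge joining $gA_T$ to $gA_U$. We call the pair $(T,U)$ \textbf{separated} if no path made of edges of positive height joins the vertex $A_T$ to the vertex $A_U$. A \textbf{dead partition} is a partition of $S$ into at least two nonempty \textbf{blocks} such that every edge between different blocks is dead.

\begin{thm}\label{pairs}
Let $\chi$ be a character of an Artin group $A_\Gamma$ with no dead vertices. Then $[\chi]\notin\Sigma^1(A_\Gamma)$ if and only if there is a dead partition in which every pair of blocks is separated.
\end{thm}

The idea behind the proof comes from Mastrocola's work on locally reducible Artin groups \cite{Ma}, which builds on that of Cumplido, Martin, and Vaskou \cite{CMV}. She groups the generators into blocks and lets each block play the role of one generator in the Artin complex. Nonpositive curvature then reduces to a girth bound for two blocks, which she gets by counting angles in a second, finer CAT(0) complex. Her blocks are connected by edges labeled $2$, while ours are chosen by $\chi$. Our finer complex is a version of the one introduced by Goldman \cite{Go} for relatively extra-large Artin groups. In large type we also complete a folded graph by adding relators, a strategy used by Schupp \cite{Sch} for Coxeter groups.

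Section \ref{background} collects the results we quote. Section \ref{block} defines the block complex and gives a criterion for embedding into it. We prove Theorem \ref{pairs} in Section \ref{pairsection}, Theorem \ref{spheres} in Section \ref{spheresection}, and Theorem \ref{large} in Section \ref{largesection}. Section \ref{future} lists two remaining questions.

\section{Artin Groups, Characters, and Complexes}\label{background}

\subsection{Artin Groups}

By van der Lek \cite{vdL}, $A_T$ is the Artin group of the subgraph spanned by $T$, and $A_T\cap A_U=A_{T\cap U}$. In particular $B(T,U)$ has no multiple edges. The presentation shows that inverting all the generators defines an automorphism of $A_\Gamma$. It also shows that if all edges leaving $T$ have even labels, then killing $S\setminus T$ defines a retraction onto $A_T$.

A word is \textbf{reduced} if it is freely reduced, and an edge path is reduced if it does not backtrack. A \textbf{syllable} of a reduced word is a maximal subword of the form $s^a$.

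\begin{thm}\label{dihedral}
Let $w$ be a reduced word in the generators $s,t$ of the Artin group of one edge with label $m\geq3$.
\begin{enumerate}
\item \cite[Lemma 6]{AS} If $w$ is nonempty and represents $1$, then it has at least $2m$ syllables. Thus $B(\{s\},\{t\})$ has girth at least $2m$.
\item \cite[Proposition 4.3]{MM} Let $p$ be the greatest length of a subword of $w$ of the form $sts\cdots$ or $tst\cdots$, and let $n$ be the corresponding number for $w^{-1}$. If $p+n\leq m$, then $w$ is geodesic. If $p+n<m$, then $w$ is the only geodesic representing its element.
\end{enumerate}
\end{thm}

\subsection{The BNS Invariant}

\begin{thm}\cite{BNS}\label{bns}
For $G$ finitely generated, $\Sigma^1(G)$ is open in $S(G)$. A subgroup $N\supseteq[G,G]$ is finitely generated if and only if $S(G,N)\subseteq\Sigma^1(G)$.
\end{thm}

\begin{thm}\cite{Me,MMV}\label{mmv}
If $L(\chi)$ is connected and dominant, then $[\chi]\in\Sigma^1(A_\Gamma)$. If $[\chi]\in\Sigma^1(A_\Gamma)$, then $L(\chi)$ is dominant.
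\end{thm}

We will use a description of $\Sigma^1$ by rays, in the spirit of Brown \cite{Br}. For a living vertex $s$, let $\bar s$ be whichever of $s,s^{-1}$ has positive height, and let $\rho_s$ be the ray $1,\bar s,\bar s^2,\dots$ in the Cayley graph. An \textbf{ascending ray} is a translate $g\rho_s$. For two ascending rays, let $\beta(\rho,\rho')\in\R\cup\{\infty\}$ be the supremum of those $h$ for which their tails can be joined through vertices of height at least $h$. Then
\begin{equation}\label{ultra}
\beta(g\rho,g\rho')=\beta(\rho,\rho')+\chi(g),\qquad
\beta(\rho,\rho'')\geq\min\{\beta(\rho,\rho'),\beta(\rho',\rho'')\}.
\end{equation}
Write $\rho\approx\rho'$ if $\beta(\rho,\rho')=\infty$. This is an invariant equivalence relation, and $s\rho_s\approx\rho_s$.

We have $[\chi]\in\Sigma^1(A_\Gamma)$ exactly when all ascending rays are equivalent. Indeed, if the vertices of height at least $0$ span a connected graph, then so do those of height at least $\chi(g)$, for every $g$. For the converse, note that every vertex is the start of an ascending ray.

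\begin{lemma}\label{deadvertices}
Let $V$ be the set of living vertices. Then $[\chi]\in\Sigma^1(A_\Gamma)$ if and only if $L(\chi)$ is dominant and $[\chi|_{A_V}]\in\Sigma^1(A_V)$.
\end{lemma}

\begin{proof}
The ends of an edge with odd label have equal height, so there is a height-preserving retraction onto $A_V$. Together with Theorem \ref{mmv}, this gives the forward direction.

Conversely, the hypotheses put all the rays $\rho_s$ in one class, and every living generator preserves this class. If $d$ is dead and $s$ is a living neighbor, then Theorem \ref{mmv} applied to $A_{\{d,s\}}$ gives $d\rho_s\approx\rho_s$. So $A_\Gamma$ preserves the class, and all ascending rays are equivalent.
\end{proof}

\subsection{Triangle Complexes}

By a \textbf{triangle complex} we mean a connected 2-dimensional simplicial complex made of Euclidean triangles of finitely many shapes. Its vertex links are graphs, with edge lengths given by angles. A simply connected triangle complex is CAT(0) if every embedded cycle in every link has length at least $2\pi$ \cite[II.4.1 and II.5.6]{BH}.

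\begin{lemma}\label{embed}
Let $f\colon W\to Z$ be a map of triangle complexes taking triangles isometrically onto triangles, with $Z$ CAT(0). Suppose that at each vertex of $W$ the map of links is injective, and that its image contains every reduced edge path of length less than $\pi$ whose endpoints it contains. Then $f$ is an isometric embedding.
\end{lemma}

\begin{proof}
Each map of links preserves distances truncated at $\pi$, so it induces an isometric embedding of Euclidean cones. Hence $f$ is locally an isometric embedding, and \cite[Proposition II.4.14]{BH} applies.
\end{proof}

\section{The Block Complex}\label{block}

Throughout, a coset is remembered together with its type. For instance, if a block $T$ consists of one generator $t$, then $gA_T$ and $g\langle t\rangle$ count as different vertices below.

\subsection{Two Blocks}

Let $T,U\subseteq S$ be disjoint and nonempty. A \textbf{crossing edge} is an edge of $\Gamma$ from $T$ to $U$. Assume that all crossing edges have label at least $4$.

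\begin{defn}
The complex $Y(T,U)$ has the following triangles for each $g\in A_{T\cup U}$:
\begin{itemize}
\item $(g,\,g\langle s\rangle,\,gA_C)$ for $C\in\{T,U\}$ and $s\in C$, with angles $(\frac\pi4,\frac\pi2,\frac\pi4)$;
\item $(g,\,g\langle s\rangle,\,gA_e)$ for $e$ a crossing edge and $s\in e$, with angles $(\frac{3\pi}8,\frac\pi2,\frac\pi8)$.
\end{itemize}
The sides $(g,g\langle s\rangle)$ have length $1$.
\end{defn}

The next proposition is essentially due to Goldman \cite{Go}. We give the proof because we need the description of the links.

\begin{prop}\label{Ycat}
The complex $Y(T,U)$ is CAT(0).
\end{prop}

\begin{proof}
The fundamental domain is a cone, and $A_{T\cup U}$ is the colimit of the stabilizers of its vertices. So $Y(T,U)$ is connected and simply connected \cite[II.12.20]{BH}.

The link of $g\langle s\rangle$ is complete bipartite, with edges of length $\pi/2$. The link of $gA_e$, for $e=\{t,u\}$, is the barycentric subdivision of $B(\{t\},\{u\})$. By Theorem \ref{dihedral}, its cycles have at least $16$ edges, each of length $\pi/8$.

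The link of $gA_C$ is the incidence graph of the elements of $gA_C$ and the cosets $h\langle s\rangle\subseteq gA_C$ with $s\in C$. Its edges have length $\pi/4$. A cycle with $4$ or $6$ edges would give a relation among nontrivial powers of two or three distinct generators, each occurring once. Van der Lek's theorem excludes this.

The link of $g$ consists of two stars with centers $T$ and $U$, whose edges have length $\pi/4$ and whose leaves are the generators, together with an arc of length $3\pi/4$ from $t$ to $u$ for each crossing edge $\{t,u\}$. An embedded cycle uses a positive even number of arcs. If it uses only two, then it also passes through a center. In all cases its length is at least $2\pi$.
\end{proof}

The following lemma plays the role of Mastrocola's exclusion of quadrilaterals. Besides bounding the girth, it controls how often the height must change around a cycle.

\begin{lemma}\label{eight}
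Every embedded cycle in $B(T,U)$ has at least eight vertices at which its two edges $g,g'$ satisfy $g^{-1}g'=s^a$ for some generator $s$ and some $a\neq0$. In particular, if $\chi$ has no dead vertices, then the height of the edges changes at eight or more vertices of the cycle.
\end{lemma}

\begin{proof}
Suppose the cycle has $n$ vertices, of which $b$ are of the stated kind. Replace each edge $g$ by the path $gA_T,g,gA_U$ to get an embedded loop in $Y(T,U)$. By van Kampen's lemma, this loop bounds a reduced diagram homeomorphic to a disc (see \cite{MW}). Interior vertices of the diagram have total angle at least $2\pi$. At a boundary vertex, the total angle is at least the distance in the link between the two directions of the loop. This distance is at least $5\pi/4$ at the $n$ vertices $g$. It is $\pi/2$ at $b$ of the other vertices, and at least $\pi$ at the rest. The Gauss--Bonnet formula gives
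\[
2\pi\leq \frac{\pi}{2}b-\frac{\pi}{4}n\leq\frac{\pi}{4}b.\qedhere
\]
\end{proof}

\subsection{Many Blocks}

\begin{defn}
Let $\PP$ be a partition of $S$ into at least two blocks. The \textbf{block complex} $Z_\PP$ has a triangle $(g,\,gA_C,\,gA_{C\cup D})$, with angles $(\frac\pi3,\frac\pi2,\frac\pi6)$ and shortest side of length $1$, for each $g\in A_\Gamma$ and each ordered pair of distinct blocks $C,D$.
\end{defn}

When there are at least three blocks and they are the ones used in \cite{Ma}, the vertices of $Z_\PP$ are the simplices of codimension at most two in the 2-complete Artin complex. The girth condition that makes that complex systolic makes $Z_\PP$ CAT(0).

\begin{prop}\label{Zcat}
If $\PP$ is a dead partition, or if $A_\Gamma$ is of large type and the blocks are single vertices, then $Z_\PP$ is CAT(0).
\end{prop}

\begin{proof}
The complex is simply connected as in Proposition \ref{Ycat}. The link of $g$ is a complete graph with edges of length $2\pi/3$, subdivided at their midpoints. The link of $gA_C$ is complete bipartite with edges of length $\pi/2$. The link of $gA_{C\cup D}$ is a copy of $B(C,D)$ with edges of length $\pi/3$, again subdivided. This graph has girth at least $6$, by Lemma \ref{eight} in the first case and Theorem \ref{dihedral} in the second.
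\end{proof}

A \textbf{chamber system} over $\PP$ is a set $\Phi$ of chambers together with, for each block $C$, a partition of $\Phi$ into \textbf{$C$-panels}. A \textbf{$\{C,D\}$-residue} is a minimal nonempty set which is a union of $C$-panels and also a union of $D$-panels. We regard it as a connected graph whose vertices are these panels and whose edges are its chambers. The system is \textbf{connected} if any two chambers are linked by a chain of overlapping panels.

A \textbf{morphism} $\phi\colon\Phi\to A_\Gamma$ is a map sending each $C$-panel injectively into a left coset of $A_C$. It maps each $\{C,D\}$-residue to a translate of $B(C,D)$. The hypothesis below is a form of the local 3-convexity of Januszkiewicz and \'Swi\k{a}tkowski \cite{JS}.

\begin{prop}\label{convex}
Suppose that $Z_\PP$ is CAT(0), that $\Phi$ is connected, and that the morphism $\phi$ satisfies the following condition on every $\{C,D\}$-residue $R$.
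\begin{itemize}
\item[$(*)$] If the images of two vertices of $R$ are joined by a reduced path $\delta$ with $0$, $1$, or $2$ edges, then $\delta$ is the image of a path in $R$ joining those vertices.
\end{itemize}
Then $\phi$ is injective on the set of chambers, on the set of panels, and on the set of residues. Moreover, the triangles of $Z_\PP$ containing an element of $\phi(\Phi)$ form a convex subcomplex.
\end{prop}

\begin{proof}
Let $W$ have a triangle for each flag (chamber, panel, residue), metrized like those of $Z_\PP$. We check the hypothesis of Lemma \ref{embed} for $W\to Z_\PP$. At a chamber, the map of links is an isomorphism. At a panel it is an embedding onto an induced subgraph, which suffices since edges have length $\pi/2$.

At a residue, the case of $(*)$ with no edges gives injectivity on vertices. Injectivity on edges follows because $\phi$ is injective on each panel. Finally, by $(*)$, a reduced path which leaves the image and returns to it crosses at least three edges of $B(C,D)$, so it has length at least $\pi$.
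\end{proof}

\section{Separation is Detected by Pairs of Blocks}\label{pairsection}

\begin{pairsagain}
Let $\chi$ be a character of an Artin group $A_\Gamma$ with no dead vertices. Then $[\chi]\notin\Sigma^1(A_\Gamma)$ if and only if there is a dead partition in which every pair of blocks is separated.
\end{pairsagain}

\begin{proof}
Suppose $[\chi]\notin\Sigma^1(A_\Gamma)$. Put $s$ and $t$ in the same block when $\rho_s\approx\rho_t$. For each block $C$, choose one of its rays $\rho_C$. The subgroup $A_C$ preserves the class of $\rho_C$. There are at least two blocks, since otherwise all ascending rays would be equivalent. Applying Theorem \ref{mmv} to the Artin group of a living edge shows that the ends of the edge lie in one block. So the partition is dead.

For distinct blocks $C,D$, the number $\beta_0=\beta(\rho_C,\rho_D)$ is finite. Assign to the vertices $gA_C$ and $gA_D$ of $B(C,D)$ the classes of $g\rho_C$ and $g\rho_D$. On the two ends of the edge $g$, the function $\beta$ takes the value $\beta_0+\chi(g)$. By \eqref{ultra}, a path of positive edges from $A_C$ to $A_D$ would give $\beta_0>\beta_0$. Hence $(C,D)$ is separated.

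For the converse, let $\PP$ be a dead partition with all pairs separated. We will enlarge the set of elements of positive height to a chamber system satisfying $(*)$.

\smallskip
\emph{Step 1: Patches.} Each coset $gA_{C\cup D}$ is the edge set of a graph $gB(C,D)$. A \textbf{patch} of type $\{C,D\}$ is a connected component $\kappa$ of the subgraph formed by the positive edges of such a graph. We write $B_\kappa$ for the whole graph containing $\kappa$. Since $\chi$ is nonzero on each block, every vertex of $gB(C,D)$ lies in exactly one patch of that graph.

Translating the definition of a separated pair, we see that the ends of an edge $q$ are never joined by a path of edges strictly higher than $q$. This has two consequences.
\begin{enumerate}
\item[(a)] An edge of $B_\kappa$ with both ends in $\kappa$ is positive, and so belongs to $\kappa$.
\item[(b)] If two edges of $B_\kappa$ share a vertex outside $\kappa$ and have their other ends in $\kappa$, then they have the same height.
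\end{enumerate}
For (b), neither edge is positive. If one were lower than the other, its ends would be joined by the other edge and a path in $\kappa$.

\smallskip
\emph{Step 2: The chamber system.} Let $\Phi$ have three kinds of chambers:
\begin{enumerate}
\item elements $q\in A_\Gamma$ of positive height;
\item pairs $(q,P)$, where $P=qA_C$ for some block $C$ and $\chi(q)\leq0$;
\item pairs $(q,\kappa)$, where $\kappa$ is a patch and $q$ is an edge of $B_\kappa$ with neither end in $\kappa$.
\end{enumerate}
In each case let $\phi$ send the chamber to $q$. For a patch $\kappa$ and an edge $q$ of $B_\kappa$, define
\[
\iota_\kappa(q)=
\begin{cases}
q&\text{if both ends of $q$ lie in $\kappa$,}\\
(q,P)&\text{if exactly one end $P$ of $q$ lies in $\kappa$,}\\
(q,\kappa)&\text{otherwise.}
\end{cases}
\]
By (a), this is a chamber. The $C$-panels of $\Phi$ are the sets $\iota_\kappa(P)$, where $P$ is a vertex of type $C$ in some $B_\kappa$, and the singletons not contained in any such set.

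We check that these sets partition $\Phi$. If $P\in\kappa$, then $\iota_\kappa(P)$ consists of the positive elements of $P$ and all the chambers $(q,P)$. It is independent of $\kappa$, and these sets are disjoint for distinct $P$ of type $C$. If $P\notin\kappa$, then each chamber of $\iota_\kappa(P)$ has the form $(q,\kappa)$, or $(q,P')$ with $P'$ of some type $D\neq C$. Such a chamber lies in none of the previous sets. It determines $P=qA_C$, and it also determines $\kappa$, which in the second case is the patch of $qB(C,D)$ containing $P'$. Thus $\Phi$ is a chamber system and $\phi$ is a morphism.

\smallskip
\emph{Step 3: Condition $(*)$.} The image of each $\iota_\kappa$ is a residue. It maps isomorphically onto $B_\kappa$, so it satisfies $(*)$.

Let $R$ be any other residue, say of type $\{D,E\}$. It contains no chamber of the first kind, no chamber $(q,P)$ with $P$ of type $D$ or $E$, and no chamber $(q,\kappa)$ with $\kappa$ of type $\{D,E\}$. If $(q,\kappa)\in R$, then its $D$-panel or its $E$-panel is therefore a singleton.

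Let $\gamma$ be a reduced path in $R$. By the last remark, every edge of $\gamma$ other than the first and last has the form $(q,P)$, with the type of $P$ different from $D$ and $E$. If two such chambers share a vertex $\iota_\kappa(P'')$ of $R$, then $P''\notin\kappa$, and (b) shows that they have the same height. So all edges of the reduced path $\phi(\gamma)$, except possibly the first and last, have one height.

Suppose a reduced path $\delta\neq\phi(\gamma)$ with at most two edges has the same endpoints as $\phi(\gamma)$. Then $\phi(\gamma)\cup\delta$ contains an embedded cycle. Along this cycle the height can change only at a vertex of $\delta$, or at the second or second-to-last vertex of $\phi(\gamma)$. That gives at most five changes, contradicting Lemma \ref{eight}. Hence $R$ satisfies $(*)$.

\smallskip
\emph{Step 4: Conclusion.} Suppose $[\chi]\in\Sigma^1(A_\Gamma)$. Then any two positive elements are joined in the Cayley graph through positive elements. So all chambers of the first kind lie in one connected component $\Phi_0$ of $\Phi$.

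Choose distinct blocks $C,D$, and let $\kappa,\kappa'$ be the patches of $B(C,D)$ containing $A_C$ and $A_D$. They are distinct because $(C,D)$ is separated. The images of $\iota_\kappa$ and $\iota_{\kappa'}$ are residues of $\Phi_0$ containing different chambers of the first kind, and both map onto $A_{C\cup D}$. This contradicts Propositions \ref{Zcat} and \ref{convex}.
\end{proof}

\section{Rational Subspheres}\label{spheresection}

Suppose for now that $\chi$ has no dead vertices. A \textbf{cluster} is the vertex set of a connected component of the graph obtained from $\Gamma$ by keeping all vertices, but only the dead edges and the edges with odd label. The value of $\chi$ at one vertex of a cluster determines its values on the rest, and $|\chi|$ is constant on the cluster. We will show that $\chi$ can be rescaled on each cluster independently without affecting separation.

Let $T,U\subseteq S$ be disjoint and nonempty, with all crossing edges dead. For a cluster $Q$, let $T_Q\subseteq T$ and $U_Q\subseteq U$ be the sets of endpoints of the crossing edges lying in $Q$.

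\begin{prop}\label{clusters}
The pair $(T,U)$ is separated if and only if $(T_Q,U_Q)$ is separated for every cluster $Q$ containing a crossing edge.
\end{prop}

\begin{proof}
The natural map $B(T_Q,U_Q)\to B(T,U)$ preserves heights, which gives the forward direction.

For the converse, call a function $f\colon A_{T\cup U}\to\F_2$ a \textbf{cut} if $f(1)=1$, if $f$ vanishes on the elements of positive height, and if $f$ sums to zero along every closed path in $B(T,U)$. If a cut exists, then $(T,U)$ is clearly separated. If $(T,U)$ is separated, then we get a cut by taking the coboundary of the indicator function of the vertices that can be reached from $A_T$ along positive edges.

The graph $B(T,U)$ is the quotient of the Bass--Serre tree of $A_T*A_U$ by the normal closure of the relators of the crossing edges. This subgroup acts freely, since $A_T$ and $A_U$ embed in $A_{T\cup U}$. So $H_1(B(T,U);\F_2)$ is spanned by the translates of the cycles $\theta_e$ traced by these relators. Here $\theta_e\in\F_2[A_e]$ is the sum of the nonempty prefixes of the relator, and it depends only on $e$. Extending $f$ linearly, the last condition on a cut says that $f(g\theta_e)=0$ for all $g$ and all crossing edges $e$.

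Edges between different clusters have even labels. So there are retractions $\pi_Q\colon A_{T\cup U}\to A_{(T\cup U)\cap Q}$, and $\chi=\sum_Q\chi\circ\pi_Q$ on $A_{T\cup U}$. If $Q$ contains a crossing edge, let $f_Q$ be a cut for $(T_Q,U_Q)$, extended by zero to $A_{(T\cup U)\cap Q}$. For a crossing edge $e$ in $Q$, the extension still vanishes on every translate of $\theta_e$, because each translate is supported in one coset of $A_{T_Q\cup U_Q}$. For the other clusters, let $f_Q$ be the indicator function of the identity. Define
\[
f(g)=\prod_Q f_Q(\pi_Q(g)).
\]
Then $f(1)=1$. If $\chi(g)>0$, then some $\pi_Q(g)$ has positive height, so $f(g)=0$. Finally, if $e$ lies in $Q$, then $\pi_Q$ is the identity on $A_e$ and the other retractions kill $A_e$. Therefore
\[
f(g\theta_e)=f_Q(\pi_Q(g)\theta_e)\prod_{Q'\neq Q}f_{Q'}(\pi_{Q'}(g))=0,
\]
and $f$ is a cut.
\end{proof}

\begin{spheresagain}
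Let $A_\Gamma$ be any Artin group. Whether $[\chi]$ lies in $\Sigma^1(A_\Gamma)$ depends only on the subgraph $L(\chi)\subseteq\Gamma$. The complement of $\Sigma^1(A_\Gamma)$ is a finite union of rational subspheres.
\end{spheresagain}

\begin{proof}
Suppose $L(\chi)=L(\chi')$. By Lemma \ref{deadvertices}, we may assume that there are no dead vertices. The two characters have the same dead edges, so they have the same dead partitions and the same clusters. On each cluster $Q$ we have $\chi'=\lambda_Q\chi$ for some $\lambda_Q\neq0$.

Whether a pair of subsets of $Q$ is separated is unchanged by positive scaling of the character. It is also unchanged by negating the character, since the automorphism inverting the generators preserves every $A_T$. By Proposition \ref{clusters}, the same pairs of blocks are separated for $\chi$ and for $\chi'$. Theorem \ref{pairs} now gives the first statement.

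The second follows by the closure argument of \cite[Proposition B]{Ko}. Let $L=L(\chi)$ with $[\chi]\notin\Sigma^1(A_\Gamma)$. Let $N_L$ be generated by the dead vertices and by the products $st$ for dead edges $\{s,t\}$. Among the homomorphisms to $\R$ vanishing on $N_L$, those with living subgraph exactly $L$ form the complement of finitely many linear subspaces. These subspaces are proper because they miss $\chi$. So a dense subset of $S(A_\Gamma,N_L)$ lies outside $\Sigma^1(A_\Gamma)$. As $\Sigma^1(A_\Gamma)$ is open, the entire subsphere lies outside it. This subsphere contains $[\chi]$, and there are only finitely many choices of $L$.
\end{proof}

\begin{cor}\label{kernels}
Let $A_\Gamma$ be any Artin group. A subgroup $N$ containing the commutator subgroup is finitely generated if and only if $\ker\psi$ is finitely generated for every character $\psi\colon A_\Gamma\to\Z$ vanishing on $N$. For the commutator subgroup itself, it suffices to test the characters with $\psi(S)\subseteq\{-1,0,1\}$.
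\end{cor}

\begin{proof}
If $N$ is finitely generated, then so is every subgroup containing it. If it is not, then by Theorem \ref{bns} the subsphere $S(A_\Gamma,N)$ meets one of the subspheres $S(A_\Gamma,N_L)$ above. Both are rational, so their intersection contains the class of an integral character $\psi$, and $\ker\psi$ is not finitely generated. For the last statement, replacing each $\psi(s)$ by its sign gives another character vanishing on $N_L$.
\end{proof}

\section{Large Type}\label{largesection}

By Theorem \ref{pairs} and Proposition \ref{clusters}, it remains to decide when a pair inside one cluster is separated. Until Section \ref{finish} we therefore assume that $\chi(s)=\pm1$ for all $s\in S$. A word is \textbf{alternating} if its letters alternately raise and lower the height. The relation of a dead edge $\{t,u\}$ with label $2k$ can be written
\begin{equation}\label{relation}
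(\bar t\bar u^{-1})^k=(\bar u^{-1}\bar t)^k.
\end{equation}

We work with directed graphs whose edges are labeled by the letters $\bar s$. Such a graph is \textbf{folded} if no two edges with the same label share an initial vertex or share a terminal vertex. For $J\subseteq S$, a \textbf{$J$-component} is a component of the graph obtained by keeping all vertices, but only the edges labeled $\bar s$ with $s\in J$. A \textbf{Schreier graph} of $A_J$ is the labeled graph of a right action of $A_J$ on a set.

\subsection{Alternating Words}

\begin{lemma}\label{polygons}
Let $e=\{t,u\}$ be a dead edge with label $2k$. Let $R$ be a folded graph in which every edge lies on a closed path labeled $(\bar t\bar u^{-1})^k$. Suppose that the label of a path in $R$ from $x$ to $y$ is equal in $A_e$ to a reduced word $v$ with at most three syllables. Then $v$ labels a path in $R$ from $x$ to $y$.
\end{lemma}

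\begin{proof}
Each vertex of $R$ has both or neither of its two possible outgoing edges, and likewise for incoming edges. Wherever a pair is missing, supply it by attaching, at a single vertex, a new $2k$-gon labeled $(\bar t\bar u^{-1})^k$. Repeat this indefinitely. In the resulting graph, both sides of \eqref{relation} label closed paths at every vertex. It is thus a Schreier graph of $A_e$, and in it $v$ labels a path from $x$ to $y$.

If this path left $R$, it would contain a reduced closed path in one of the attached trees of polygons. It would then go around a polygon, which takes at least $2k\geq4$ syllables.
\end{proof}

\begin{lemma}\label{alternating}
Let $A_\Gamma$ be of large type. If a reduced alternating word $w$ is equal in $A_\Gamma$ to a reduced word $v$ with at most three syllables, then $w$ and $v$ are the same word.
\end{lemma}

\begin{proof}
There is nothing to prove if the group is free. Suppose that $\Gamma$ is a single edge $\{t,u\}$ with label $m\geq3$. If $\chi(t)=\chi(u)$, then in the notation of Theorem \ref{dihedral}(2) we have $p+n\leq2$ for $w$ and $p+n\leq3$ for $v$. So $v$ is a geodesic, and $w$ is the only one. If $\chi(t)=-\chi(u)$, then the edge is dead, and $w$ labels a path in a single polygon labeled $(\bar t\bar u^{-1})^{m/2}$. By Lemma \ref{polygons}, $v$ labels a path in this polygon with the same endpoints. So $wv^{-1}$ is freely equal to a power of $tu$ or $ut$, and abelianizing shows that the exponent is zero.

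In general, let $\PP$ be the partition of $S$ into single vertices, and let $w_0,\dots,w_n$ be the prefixes of $w$. Consecutive letters of $w$ involve different generators. So we can make $\Phi=\{0,\dots,n\}$ a connected chamber system by declaring $\{i-1,i\}$ an $s$-panel when the $i$th letter is $s^{\pm1}$, with all other panels singletons. Set $\phi(i)=w_i$.

To check $(*)$, choose chambers $i,j$ in the two given panels of a residue. Following $\delta$ expresses $w_i^{-1}w_j$ as a reduced word with at most three syllables. By the two-generator case, this is the word read along $w$ from $i$ to $j$. So $\delta$ is the image of a path in the residue between the two panels, and Proposition \ref{convex} applies.

If $v$ is a word in two generators, then $w_0$ and $w_n$ lie in one coset of the subgroup they generate. Injectivity on residues shows that $w$ is a word in the same two generators, and we are done.

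Otherwise $v=r^as^bt^c$ with $r,s,t$ distinct. The path in $Z_\PP$ with vertices $A_{\{r,s\}}$, $r^a\langle s\rangle$, $wA_{\{s,t\}}$ makes an angle $\pi$ at its middle vertex, so it is a geodesic. Its endpoints lie in the convex subcomplex of Proposition \ref{convex}, and hence so does its middle vertex. Thus some prefix $w_i$ lies in $r^a\langle s\rangle$. Write $w=w_iw'$. In $A_\Gamma$ we have $w_i=r^as^{b'}$ and $w'=s^{b-b'}t^c$ for some $b'$. By the previous paragraph these are equalities of words, so $w$ is $v$.
\end{proof}

\subsection{Completing a Folded Graph}

Now let $S=T\sqcup U$, with $T$ and $U$ nonempty and all crossing edges dead. A \textbf{line} in a labeled graph is an embedded bi-infinite directed path whose edges all have the same label.

\begin{lemma}\label{faithful}
Let $\Omega$ be a connected folded graph with at least one edge, such that:
\begin{enumerate}
\item every edge lies on a line;
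\item for each crossing edge $e$, every $e$-component containing both labels is a Schreier graph of $A_e$;
\item for $C\in\{T,U\}$, if the label of a path from $x$ to $y$ in a $C$-component is equal in $A_C$ to $s^a$, where $s\in C$ and $a\in\Z$, then $s^a$ labels a path from $x$ to $y$.
\end{enumerate}
Then every path in $\Omega$ whose label is trivial in $A_\Gamma$ is closed.
\end{lemma}

\begin{proof}
The three conditions pass to the cover of $\Omega$ given by the kernel of $\pi_1(\Omega)\to A_\Gamma$. This cover maps to the Cayley graph of $A_\Gamma$, and it suffices to show that this map is injective on vertices.

Form a triangle complex $W$ with one triangle for each flag $x\in\ell\subseteq R$ in the cover. Here $x$ is a vertex, $\ell$ is a line, and $R$ is a $T$-component, a $U$-component, or an $e$-component containing both labels of a crossing edge $e$. We apply Lemma \ref{embed} to the natural map $W\to Y(T,U)$, using the links described in Proposition \ref{Ycat}.

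At an $e$-component, the map of links is an isomorphism by (2). At a line, it is an embedding onto an induced subgraph of a graph with edges of length $\pi/2$.

At a $C$-component, it is injective by (3). If a coset $g\langle s\rangle$ is in the image, then so are all its elements and the edges leading to them. A reduced path leaving the image must therefore go from an element to a coset $g\langle s\rangle$ outside the image. By (3), the next element is outside the image, and hence so is the next coset. The path needs at least four edges to return, so it has length at least $\pi$.

At a vertex $x$, the link embeds as the subgraph induced by the generators labeling edges at $x$, the centers of the stars containing them, and the midpoints of the arcs between them. A reduced path can leave this subgraph in two ways. It can start at a center, go to a missing generator, and continue along a whole arc. Or it can start at a generator, follow an arc to a missing generator, and continue for at least $\pi/4$. Either way it travels at least $\pi$ before returning.
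\end{proof}

Define a graph with vertices $o,p,q$, an edge labeled $x_t$ from $o$ to $p$ for each $t\in T$, and an edge labeled $x_u$ from $o$ to $q$ for each $u\in U$. For each crossing edge $e=\{t,u\}$, attach at $o$ a cycle labeled $(x_tx_u^{-1})^{m_e/2}$. Let $\Theta(T,U)$ be the result of folding this graph \cite{St}. Each of its vertices is a source or a sink. Its loops at $o$ represent the subgroup $H(T,U)$ of the free group generated by the labels of these cycles and by all $x_tx_{t'}^{-1}$ and $x_ux_{u'}^{-1}$, for $t,t'\in T$ and $u,u'\in U$. In particular, $p$ and $q$ are identified in $\Theta(T,U)$ exactly when $x_tx_u^{-1}\in H(T,U)$.

\begin{prop}\label{twoblocks}
If $(T,U)$ is separated, then $p\neq q$ in $\Theta(T,U)$. If $A_\Gamma$ is of large type, then the converse holds.
\end{prop}

\begin{proof}
Among the edges of $B(T,U)$ of nonnegative height, consider the component containing the edge $1$. Its edges of height zero form its stabilizer $M$ in $\ker\chi$. The subgroup $M$ contains all $\bar t^{-1}\bar t'$ and $\bar u^{-1}\bar u'$. For a crossing edge with label $2k$, it also contains $(\bar t^{-1}\bar u)^k=(\bar u\bar t^{-1})^k$, since the prefixes of the second word have heights $0$ and $1$. So $x_s\mapsto\bar s^{-1}$ maps $H(T,U)$ into $M$. If $p=q$, then $\bar t^{-1}\bar u\in M$. Translating by $\bar t$ joins the edges $\bar t$ and $\bar u$ by positive edges, so $(T,U)$ is not separated.

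Now suppose that $A_\Gamma$ is of large type and $p\neq q$. We enlarge $\Theta=\Theta(T,U)$ to a graph satisfying Lemma \ref{faithful}.

\smallskip
\emph{Step 1: The graph $\Lambda$.} Reverse each edge $x_s$ of $\Theta$ and relabel it $\bar s$. Give the vertices heights $0$ and $1$ so that every edge goes up. Then $o$ has height $1$, while $p$ and $q$ have height $0$. Form a folded graph $\Lambda$ by attaching three chains to $\Theta$:
\begin{itemize}
\item a \textbf{stem} $o=o_1,o_2,\dots$, with an edge $\bar s$ from $o_i$ to $o_{i+1}$ for every $s\in S$;
\item a \textbf{tail} $p=p_0,p_{-1},\dots$, with an edge $\bar t$ from $p_{i-1}$ to $p_i$ for every $t\in T$;
\item a tail $q=q_0,q_{-1},\dots$, with an edge $\bar u$ from $q_{i-1}$ to $q_i$ for every $u\in U$.
\end{itemize}
The subscripts are heights. The $T$-component of $o$ consists of the stem, the first tail, and the edges $\bar t$ from $p$ to $o$. It is the Schreier graph of $A_T$ acting on $\Z$ through $\chi$. The analogous statement holds for $U$.

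If $(T,U)$ were not separated, there would be a relation $g_1\cdots g_n=1$ with factors alternately in $A_T$ and $A_U$, with $g_1\in A_T$ and $g_n\in A_U$, and with $\chi(g_1\cdots g_i)>0$ for $0<i<n$. Starting at $p$, this product can be read in $\Lambda$, since it changes factors only on the stem. The resulting path ends at $q$ and has trivial label. So it is enough to embed $\Lambda$ in a graph $\Omega$ satisfying Lemma \ref{faithful}.

\smallskip
\emph{Step 2: Short words in $e$-components.} Let $R$ be an $e$-component of $\Lambda$, where $e=\{t,u\}$ is a crossing edge with label $2k$. Suppose that the label of a path in $R$ from $z$ to $z'$ is equal in $A_e$ to a reduced word $v$. We claim:
\begin{enumerate}
\item[(a)] If $v$ has at most two syllables, then it labels a path in $R$ from $z$ to $z'$.
\item[(b)] If $v$ has three syllables, its first letter cannot be read in $R$ starting at $z$, and its last letter cannot be read in $R$ ending at $z'$, then $v$ is alternating of length three.
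\end{enumerate}

If $o\notin R$, then $R\subseteq\Theta$, so all paths in $R$ have alternating labels. By Lemma \ref{alternating}, any such $v$ with at most three syllables labels a path in $R$ from $z$ to $z'$. This proves (a), and (b) is vacuous.

If $o\in R$, then $R$ consists of the $e$-labeled edges of the stem and tails, together with the cycle in $\Theta$ traced from $o$ by $(\bar t^{-1}\bar u)^k$. Every edge of $R$ outside the tails lies on a closed path labeled $(\bar t\bar u^{-1})^k$. Complete each tail edge to such a closed path by attaching a new alternating arc with $2k-1\geq3$ edges. The enlarged graph is folded, so by Lemma \ref{polygons} any such $v$ with at most three syllables labels a path in it from $z$ to $z'$. If this path enters an arc, it traverses the whole arc, which takes at least three syllables. This proves (a). In (b), the path both begins and ends by traversing an arc, and with only three syllables it must be a single arc of length three.

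\smallskip
\emph{Step 3: The graph $\Omega$.} For each $s\in S$, extend every $\{s\}$-component of $\Lambda$, including isolated vertices, to a line by attaching new rays. Call the result $\Lambda^+$. Call a new vertex \textbf{upper} or \textbf{lower} according to whether its ray goes up or down from $\Lambda$.

For each crossing edge $e$ and each $e$-component $R$ of $\Lambda$, let $R^+$ be the $e$-component of $\Lambda^+$ containing $R$. Let $\Omega_R$ be the Schreier graph of the cosets of the image of $\pi_1(R)$ in $A_e$. The natural map $R^+\to\Omega_R$ is injective. Indeed, suppose that $zs^a$ and $z'r^b$ have the same image, where $z,z'\in R$ and $r,s\in e$. Then some path in $R$ from $z$ to $z'$ has label equal to $s^ar^{-b}$ in $A_e$, and (a) shows that $zs^a=z'r^b$ in $R^+$.

Let $\Omega$ be obtained by gluing each $\Omega_R$ to $\Lambda^+$ along $R^+$. The height function extends to $\Omega$. The gluing adds no edges at vertices of $\Lambda$. At a new vertex of a ray labeled $\bar s$, it adds exactly one line labeled $\bar r$ for each crossing edge $\{s,r\}$. A vertex outside $\Lambda^+$ lies in a single $\Omega_R$ and on exactly two lines, one for each block. Hence $\Omega$ is folded and satisfies condition (1) of Lemma \ref{faithful}. The same description shows that a vertex meeting both labels of $e$ lies in some $\Omega_R$ of type $e$, which gives condition (2).

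\smallskip
\emph{Step 4: Condition (3).} By symmetry, it suffices to treat a $T$-component $K$ of $\Omega$. If $o\in K$, then $K$ is a Schreier graph of $A_T$ and there is nothing to prove. Otherwise, we claim that the vertices of $K$ lying on two or more of its lines have heights in a set of the form $\{h,h+1\}$. Call these the branch vertices.

If $K$ meets $\Lambda$, then its branch vertices lie in one $T$-component of $\Lambda$. That component is contained in $\Theta$ or is a single tail vertex, so the claim holds.

If $K$ misses $\Lambda$, then its branch vertices are new vertices of rays with labels in $U$. Let $x\neq y$ be two of them on a common line of $K$. This line lies in some $\Omega_R$, say of type $\{t,u\}$, and $x,y$ lie on rays labeled $\bar u$ attached at vertices $z,z'\in R$. The path from $z$ through $x$ and $y$ to $z'$ has a label $v$ with three syllables. By the definition of $\Omega_R$, this label is equal in $A_e$ to that of a path in $R$ from $z$ to $z'$. By (b), we have $v=(\bar u\bar t^{-1}\bar u)^{\pm1}$. So one of $x,y$ is upper, the other is lower, and the upper one is higher by exactly $1$. Any two branch vertices of $K$ are linked by a chain of such pairs. Hence all the upper ones have one height $h+1$ and all the lower ones have height $h$. This proves the claim.

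A reduced path in $K$ changes lines only at branch vertices. By the claim, its label has the form $r^bwr'^c$, where $r,r'\in T$ and $w$ is reduced and alternating (any of the three pieces may be empty). If this label equals $s^a$ in $A_T$, then $w=r^{-b}s^ar'^{-c}$ in $A_T$. By Lemma \ref{alternating}, the same equality holds in the free group. So the label of the path is $s^a$ itself, and condition (3) holds.
\end{proof}

\subsection{Computing the Invariant}\label{finish}

We return to an arbitrary character $\chi$.

\begin{largeagain}
Let $A_\Gamma$ be of large type. Then $[\chi]\in\Sigma^1(A_\Gamma)$ if and only if $L(\chi)$ is dominant and $H_\chi=F_\chi$. In an arbitrary Artin group these two conditions are sufficient. They are also necessary provided that no edge labeled $2$ joins two vertices which both lie on dead edges.
\end{largeagain}

\begin{proof}
It is enough to prove the last two statements. By Lemma \ref{deadvertices}, we may assume that there are no dead vertices. Since $|\chi|$ is constant on each cluster, Proposition \ref{twoblocks} applies, after scaling, to pairs within a cluster.

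Suppose $[\chi]\notin\Sigma^1(A_\Gamma)$, and take a partition as in Theorem \ref{pairs}. Start with a vertex $o$, a vertex $p_C$ for each block $C$, and an edge $x_s$ from $o$ to $p_C$ for each $s\in C$. Consider a pair of blocks $\{T,U\}$ and a cluster $Q$ containing an edge between them. By Propositions \ref{clusters} and \ref{twoblocks}, the vertices $o,p,q$ of $\Theta(T_Q,U_Q)$ are distinct. Glue in this graph by identifying them with $o,p_T,p_U$ and identifying equally labeled edges at $o$. Do this for all such $\{T,U\}$ and $Q$.

The result is folded. Indeed, an edge $x_s$ ending at $p_C$ comes from $o$ if $s\in C$, and otherwise it lies in the one piece determined by $C$, the block of $s$, and the cluster of $s$. Every generator of $H_\chi$ labels a loop at $o$. If $s$ and $t$ lie in different blocks, then $x_sx_t^{-1}$ does not. Hence $H_\chi\neq F_\chi$, which proves sufficiency.

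Now suppose that $H_\chi\neq F_\chi$ and that the hypothesis on edges labeled $2$ holds. Put $s$ and $t$ in the same block when $x_sx_t^{-1}\in H_\chi$. This is a dead partition. Let $T,U$ be distinct blocks, and let $Q$ be a cluster containing an edge between them. Then $H(T_Q,U_Q)\leq H_\chi$, so $p\neq q$ in $\Theta(T_Q,U_Q)$. Every vertex of $T_Q\cup U_Q$ lies on a dead edge, so $A_{T_Q\cup U_Q}$ is of large type. By Proposition \ref{twoblocks}, the pair $(T_Q,U_Q)$ is separated. Proposition \ref{clusters} shows that $(T,U)$ is separated, and Theorem \ref{pairs} gives $[\chi]\notin\Sigma^1(A_\Gamma)$.
\end{proof}

\begin{exm}\label{example}
Let $T=\{t_0,t_1,t_2\}$ and $U=\{u_0,u_1,u_2\}$ span two triangles with all labels $3$. Join them by edges with the following labels, where $k\geq2$ and the dash means that there is no edge.
\[
\begin{array}{c|ccc}
 &u_0&u_1&u_2\\\hline
t_0&-&4&4\\
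t_1&4&6&6\\
t_2&4&6&2k
\end{array}
\]
The character sphere is a circle. The living subgraph is connected and dominant except at $\pm[\chi]$, where $\chi$ is $1$ on $T$ and $-1$ on $U$. There it consists of the two triangles.

Fold the graph defining $\Theta(T,U)$, leaving out the cycle for $\{t_2,u_2\}$. The result has sources $o,a,b$ and sinks $p,q,c$, with the following edges (we write $s$ for $x_s$).
\[
\begin{array}{c|ccc}
 &p&q&c\\\hline
o&t_0,t_1,t_2&u_0,u_1,u_2&-\\
a&u_0&t_1,t_2&u_1,u_2\\
b&u_1,u_2&t_0&t_1,t_2
\end{array}
\]
The word $(x_{t_2}x_{u_2}^{-1})^3$ already labels a loop at $o$. If $3$ divides $k$, then the omitted cycle changes nothing, and $H_\chi\neq F_\chi$. Otherwise $x_{t_2}x_{u_2}^{-1}\in H_\chi$, and $H_\chi=F_\chi$. So the commutator subgroup of $A_\Gamma$ is finitely generated exactly when $3$ does not divide $k$.
\end{exm}

\section{Future Directions}\label{future}

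Theorem \ref{pairs} and Proposition \ref{clusters} hold for all Artin groups. The large type hypothesis enters only through Lemma \ref{alternating}, which fails for commuting generators because $\bar s\bar t^{-1}=\bar t^{-1}\bar s$. For this reason we have not answered the question in \cite{EF} for all 2-dimensional Artin groups.

\begin{question}
Is there an algorithm which decides whether a pair of blocks is separated in a 2-dimensional Artin group?
\end{question}

The block complex used here only involves pairs of blocks. Keeping the cosets for larger unions of blocks, as in \cite{Ma}, may give information about the higher invariants of Bieri and Renz.

\begin{question}
Is the complement of $\Sigma^n(A_\Gamma)$ a finite union of rational subspheres for every Artin group and every $n$?
\end{question}

\end{document}
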